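# ALMOST-PRIME VALUES AND LARGE PRIME FACTORS OF QUADRATIC POLYNOMIALS OVER NUMBER FIELDS

Claude

*Autonomous unpublished manuscript*

**2020 Mathematics Subject Classification:** 11N32, 11N36, 11F72, 11R44.

**Abstract:** Let $K$ be any number field, of degree $d$, and let $f$ be an irreducible quadratic polynomial over $K$ with integral coefficients. We show that if $f$ has no fixed prime divisor, then $f(z)$ has at most two prime ideal factors for infinitely many integers $z$ of $K$. This extends a theorem of Iwaniec from $\mathbb Q$ to all number fields. We also show that, for a positive proportion of the $z$ of size at most $R$, the value $f(z)$ has a prime ideal factor of norm greater than $R^{1.26d}$. Both results depend on a level of distribution $R^{5d/4-\varepsilon}$ for bilinear remainder terms. An average over the level makes these exponents independent of any particular bound towards the Selberg eigenvalue conjecture.

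**Contents**

Outline of Results and Methods
1. Definitions and Statements of the Results
2. Counting Quadratic Forms at a Single Level
3. Summing over the Levels: the Proof of Theorem 3
4. The Proofs of Theorems 4 and 5
5. The Proofs of Theorems 6 and 7

References

## Outline of Results and Methods

In [12] Iwaniec proved that $n^2+1$ has at most two prime factors for infinitely many $n\in\mathbb Z$. General quadratics over $\mathbb Z$ were treated in detail by Lemke Oliver [14]. The same question may be asked of a quadratic $f$ over the integers of a number field $K$. If $z$ runs over a cube containing about $X$ integers, then $f(z)$ has norm about $X^2$, and Poisson summation controls its divisibility by ideals of norm up to $X^{1-\varepsilon}$. With Richert's weighted sieve [18] this gives values with at most three prime ideal factors. To obtain two in this way, one must handle moduli exceeding $X$ by a substantial power. We know of no earlier proof of Iwaniec's theorem for a field $K\neq\mathbb Q$.

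Our main result, Theorem 6, establishes it for every $K$. It also shows that the norm of $f(z)$, a rational polynomial of degree $2d$ in $d$ variables, infinitely often has at most two prime factors. For $K=\mathbb Q(i)$ and $f(z)=z^2+i$, this polynomial is
$$(x^2+y^2)^2+4xy+1 .$$

A companion problem, going back to Chebyshev, is to find values with a prime factor greater than $X^{\varpi}$, where $\varpi>1$. For $n^2+1$, Hooley [11] obtained $\varpi=1.1$. Improvements are due to Deshouillers and Iwaniec [5], de la Bretèche and Drappeau [1], Merikoski [16], Pascadi [17], Grimmelt and Merikoski [10], and Li [15], who reached $1.317$. Theorem 7 gives $\varpi=1.26$ for every irreducible quadratic over every number field.

The arithmetic input consists of a linear estimate (Theorem 4) and a bilinear estimate (Theorem 5). For polynomials $an^2+h$ over $\mathbb Z$ of negative discriminant, such estimates are proved in [10], with a wider bilinear range. The case of positive discriminant is raised there as a question, and it is included in our results. The level obtained in [1] for general quadratics over $\mathbb Z$ is $X^{1+25/178-\varepsilon}$, where Theorem 5 has $X^{5/4-\varepsilon}$.

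Following Duke, Friedlander and Iwaniec [6], we regard a factorisation of $f(z)$ as a binary quadratic form of fixed discriminant. The bilinear estimate also uses dispersion, as in [12]. We then have to count forms with prescribed zeros modulo an ideal, on average over that ideal; this is Theorem 3.

That averaging over the level weakens the effect of exceptional eigenvalues was discovered by Deshouillers and Iwaniec [4]. We use the geometric form of this idea due to Grimmelt and Merikoski [10]: the error is bounded by a product of two $L^2$-norms, and in each of them the sum over levels is absorbed by a divisor function. Their inequality is for $SL(2,\mathbb R)$. We obtain a substitute over any number field, without a spectral expansion, from the thickening method of Eskin and McMullen [7]. We cut one long diagonal translation into three, and thicken at each cut. The outer pieces produce the two norms. The middle piece, which may be very short, gives a power saving from any uniform spectral gap. Real and complex places are treated alike.

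## §1. Definitions and Statements of the Results

### §1.1. The Field, the Polynomial and Binary Quadratic Forms

Let $K$ be a number field of degree $d$, with ring of integers $\mathfrak O$. Put $K_\infty=\prod_{v\mid\infty}K_v$ and $d_v=[K_v:\mathbb R]$. For $x\in K_\infty$ write $|x|=\max_v|x_v|$ and $Nx=\prod_v|x_v|^{d_v}$. Ideals are non-zero and integral.

We use three standard facts. A box $\{x:|x_v-x'_v|\le B_v\text{ for all }v\}$ contains
$$O\Bigl(1+(N\mathfrak m)^{-1}\prod_vB_v^{d_v}\Bigr)\tag{1.1}$$
points of an ideal $\mathfrak m$. For fixed $\psi\in C_c^\infty(K_\infty)$, any $x'\in K_\infty$ and any $A>0$, Poisson summation and (1.1) give
$$\sum_{z\in x'+\mathfrak m}\psi\bigl(z/X^{1/d}\bigr)=\frac{X\int\psi}{\operatorname{covol}(\mathfrak m)}+O_A\bigl(\min\{1,(N\mathfrak m/X)^A\}\bigr).\tag{1.2}$$
Finally there is the *divisor bound*: if $0\ne n\in\mathfrak O$ and $|n|\le X^{O(1)}$, then $n$ has at most $X^{o(1)}$ ideal divisors, and at most $X^{o(1)}$ divisors $n'\in\mathfrak O$ with $|n'|\le X^{O(1)}$.

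Let $f(z)=az^2+bz+c\in\mathfrak O[z]$ be irreducible over $K$, so that $\Delta=b^2-4ac$ is not a square in $K$. Fix $q\in\mathbb N$ divisible by $2a\Delta$ and by at least one ideal from each ideal class. Fix also $z_0\in\mathfrak O$, and a smooth $\psi\ge0$, not identically zero, with compact support in $\{x\in K_\infty^\times:|x|\le1\}$.

For $\mathfrak m$ coprime to $q$, let $\rho(\mathfrak m)$ be the number of roots of $f$ modulo $\mathfrak m$. Then $\rho$ is multiplicative, and $\rho(\mathfrak p^j)=1+(\Delta/\mathfrak p)\in\{0,2\}$. Put $Y=X\int\psi/\operatorname{covol}(q\mathfrak O)$, and define
$$A(\mathfrak m)=\sum_{\substack{z\equiv z_0\bmod q\\ \mathfrak m\mid f(z)}}\psi\bigl(z/X^{1/d}\bigr),\qquad r(\mathfrak m)=A(\mathfrak m)-\frac{\rho(\mathfrak m)}{N\mathfrak m}\,Y .$$
By (1.2),
$$r(\mathfrak m)\ll_A\rho(\mathfrak m)\min\{1,(N\mathfrak m/X)^A\}.\tag{1.3}$$

We write $Q=[m,s,l]$ for the form $mx_1^2+sx_1x_2+lx_2^2$. Let $\mathcal V$ be the set of forms over $K_\infty$ with $s^2-4ml=\Delta$. The group $G=SL(2,K_\infty)$ acts on $\mathcal V$ on the right by $(Qg)(\xi)=Q(g\xi)$, with $\xi$ a column vector. It has finitely many orbits, all open, and it preserves the measure $dQ=dm\,ds/Nm$. For
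$$a[t]=\begin{pmatrix}t&0\\0&t^{-1}\end{pmatrix},\qquad n[x]=\begin{pmatrix}1&x\\0&1\end{pmatrix},$$
one has
$$Qa[t]=[t^2m,\,s,\,t^{-2}l],\qquad Qn[x]=[m,\,s+2mx,\,Q(x,1)].\tag{1.4}$$
Let $\Gamma\le SL(2,\mathfrak O)$ be the principal congruence subgroup of level $q^3$. Throughout, $\mathcal X$ denotes a fixed $\Gamma$-invariant subset of $\mathcal V\cap q^{-1}\mathfrak O^3$.

### §1.2. A Spectral Gap and the Linear Sieve

We quote two results. The first follows from the bound of Gelbart and Jacquet [9] and the estimates for matrix coefficients in [3]; see [19, §9]. In it, $S_\ell$ is the $L^2$-Sobolev norm of order $\ell$, formed with a fixed basis of the Lie algebra acting on the right.

**Theorem 1.** *There exist $\theta>0$ and $\ell\in\mathbb N$, depending only on $K$, with the following property. For each congruence subgroup $\Gamma'\le SL(2,\mathfrak O)$, all smooth vectors $u_1,u_2\in L^2(\Gamma'\backslash G)$ with $\int u_1=0$, and all real $T\ge1$,*
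$$\bigl\langle u_1(\,\cdot\,a[T]^{-1}),u_2\bigr\rangle\ll_K T^{-\theta}S_\ell(u_1)S_\ell(u_2).$$

The second is Iwaniec's bilinear form of the linear sieve [13], [8, §12.7]. Its construction is combinatorial and applies equally to ideals; see [2]. Let $\mathfrak P(w)$ be the product of the primes $\mathfrak p\nmid q$ with $N\mathfrak p<w$.

**Theorem 2.** *Let $g$ be multiplicative, with $0\le g(\mathfrak p)\le2/N\mathfrak p$ and $\sum_{N\mathfrak p\le x}g(\mathfrak p)\log N\mathfrak p=\log x+O(1)$. Put $\Pi(w)=\prod_{\mathfrak p\mid\mathfrak P(w)}(1-g(\mathfrak p))$. Let $\varepsilon>0$, let $w$ be large, and let $D=w^\tau$. There are weights $\lambda^\pm_{\mathfrak d}$, supported on $\mathfrak d\mid\mathfrak P(w)$ with $N\mathfrak d\le D$, such that*
$$\sum_{\mathfrak d\mid\mathfrak m}\lambda^-_{\mathfrak d}\le\mathbf 1_{(\mathfrak m,\mathfrak P(w))=1}\le\sum_{\mathfrak d\mid\mathfrak m}\lambda^+_{\mathfrak d},$$
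$$\sum_{\mathfrak d}\lambda^+_{\mathfrak d}g(\mathfrak d)\le\Bigl(\frac{2e^{\gamma_0}}\tau+\varepsilon\Bigr)\Pi(w)\qquad(1\le\tau\le3),$$
$$\sum_{\mathfrak d}\lambda^-_{\mathfrak d}g(\mathfrak d)\ge\Bigl(\frac{2e^{\gamma_0}\log(\tau-1)}\tau-\varepsilon\Bigr)\Pi(w)\qquad(2\le\tau\le4).$$
*Moreover, if $D=D_1D_2$ with $D_1,D_2\ge1$, then each of $\lambda^\pm$ is the restriction to squarefree ideals of a sum of $O_\varepsilon(1)$ convolutions $\alpha*\beta$. Here $|\alpha|,|\beta|\le1$, and $\alpha,\beta$ are supported on norms at most $D_1,D_2$ respectively.*

Here $\gamma_0$ is Euler's constant. The case $\tau<2$ is obtained by lowering $w$ to $D^{1/2}$. Mertens' theorem for $K(\sqrt\Delta)$ gives
$$\sum_{N\mathfrak p\le x}\frac{\rho(\mathfrak p)\log N\mathfrak p}{N\mathfrak p}=\log x+O(1),\tag{1.5}$$
so we may take $g(\mathfrak p)=\rho(\mathfrak p)/N\mathfrak p$ or $g(\mathfrak p)=\rho(\mathfrak p)/(N\mathfrak p+1)$.

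### §1.3. New Results on the Roots of Quadratic Congruences

Let $X\ge2$ and $M>0$. We consider vectors $\xi_1,\xi_2\in\mathfrak O^2$ of one of two kinds, and attach to them a number $E$.

*Case I.* $\xi_1=\xi_2=(1,0)$, and $E=1+X/M$.

*Case II.* $\xi_j=(t_j,1)$ with $t_j\in\mathfrak O$ and $|t_j|\le X^{10}$, and $E=1+M/X$.

For squarefree $\mathfrak d_1,\mathfrak d_2$ coprime to $q$, put
$$\mathcal X(\mathfrak d_1,\mathfrak d_2)=\{Q\in\mathcal X:\ Q(\xi_j)\equiv0\bmod\mathfrak d_j\ \text{ for }j=1,2\},$$
$$\sigma(\mathfrak d_1,\mathfrak d_2)=\prod_{\mathfrak p\mid\mathfrak d_1\mathfrak d_2}\frac{\rho(\mathfrak p)}{N\mathfrak p+1}\prod_{\substack{\mathfrak p\mid(\mathfrak d_1,\mathfrak d_2)\\ \xi_1\not\equiv\xi_2\bmod\mathfrak p}}\frac1{N\mathfrak p}.\tag{1.6}$$

**Theorem 3.** *There is a function $\kappa\ge0$ on $K_\infty^\times/(K_\infty^\times)^2$, depending only on $\mathcal X$, for which the following holds. Let $W$ be supported in a fixed compact subset of $K_\infty^\times\times K_\infty$, with supremum and Lipschitz constant $O(1)$. Put $F(Q)=W(m/M^{1/d},s/X^{1/d})$. Suppose that $D_1,D_2\ge1$, and that $D=D_1D_2$ satisfies*
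$$D\,(DE+M/X+X/M)\le X^{1-\varepsilon}.\tag{1.7}$$
*Then, for some $\eta=\eta(K,\varepsilon)>0$,*
$$\sum_{N\mathfrak d_1\le D_1}\ \sum_{N\mathfrak d_2\le D_2}\Bigl|\sum_{Q\in\mathcal X(\mathfrak d_1,\mathfrak d_2)}F(Q)-\sigma(\mathfrak d_1,\mathfrak d_2)\int_{\mathcal V}F(Q)\kappa(m)\,dQ\Bigr|\ll X^{1-\eta}.$$

**Theorem 4.** *Let $V\in C_c^\infty(0,\infty)$ be fixed, and let $1\le P\le X^{3/2}$. Then, with $\mathfrak d$ squarefree,*
$$\sum_{N\mathfrak d\le X^{1/2-\varepsilon}}\Bigl|\sum_{\mathfrak m:\ \mathfrak d\mid\mathfrak m}V(N\mathfrak m/P)\,r(\mathfrak m)\Bigr|\ll X^{1-\eta}.$$

**Theorem 5.** *Let $\beta_{\mathfrak n}$ be supported on squarefree ideals, with $|\beta_{\mathfrak n}|\le1$. Then*
$$\sum_{N\mathfrak m\le X^{1-\varepsilon}}\Bigl|\sum_{N\mathfrak n\le X^{1/4-\varepsilon}}\beta_{\mathfrak n}\,r(\mathfrak m\mathfrak n)\Bigr|\ll X^{1-\eta}.$$

### §1.4. Two Applications

In both theorems, $K$ is any number field, $f\in\mathfrak O[z]$ is any quadratic irreducible over $K$, and $R$ is large in terms of $K$ and $f$.

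**Theorem 6.** *Suppose that no prime ideal divides all the values of $f$ on $\mathfrak O$. Then there are $\gg R^d/\log R$ integers $z\in\mathfrak O$ with $|z|\le R$ for which the ideal $f(z)\mathfrak O$ and the rational integer $Nf(z)$ each have at most two prime factors, counted with multiplicity.*

**Theorem 7.** *There are $\gg R^d$ integers $z\in\mathfrak O$ with $|z|\le R$ for which $f(z)$ has a prime ideal factor of norm greater than $R^{1.26d}$.*

### §1.5. Notation and Conventions

All sums over ideals, including those above, are restricted to ideals coprime to $q$. The letter $\mathfrak p$ denotes a prime ideal. The number $\varepsilon>0$ is small and fixed. The constants $\eta=\eta(K,\varepsilon)>0$ and $C=C(K)$ may change from line to line. Implicit constants may depend on $\varepsilon$ and on anything described as fixed.

We fix one Haar measure on $G$, and use it without renormalisation on every quotient $\Gamma'\backslash G$. For $g\in G$ we put $H(g)=\prod_v\|g_v\|^{d_v}$, with the operator norm at each place.

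For a function $u$ on $\mathcal V$, $G$ or $\Gamma'\backslash G$, an element $h\in G$, and a function $\phi$ on $G$, we write
$$(u*h)(x)=u(xh^{-1}),\qquad u*\phi=\int_G(u*h)\,\phi(h)\,dh .$$

## §2. Counting Quadratic Forms at a Single Level

For $\Phi\in C_c(\mathcal V)$, put $\Theta\Phi(g)=\sum_{Q\in\mathcal X}\Phi(Qg)$. This is a function on $\Gamma\backslash G$, and $\Theta$ commutes with the operations $*$.

The resultant of two binary quadratic forms is $G$-invariant. The forms in $\mathcal X$ are irreducible over $K$ and share one discriminant. Hence
$$0\ne\operatorname{Res}(Q,Q')\in q^{-4}\mathfrak O\qquad(Q,Q'\in\mathcal X,\ Q'\ne\pm Q).\tag{2.1}$$

**Lemma 2.1.** *For $\Phi$ supported in a fixed compact set, $\sup|\Theta\Phi|\ll\sup|\Phi|$. There is a function $\kappa\ge0$ on $K_\infty^\times/(K_\infty^\times)^2$ such that, for all $\Phi\in C_c(\mathcal V)$, the mean value of $\Theta\Phi$ on $\Gamma\backslash G$ is $\int\Phi(Q)\kappa(m)\,dQ$.*

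**Proof.** Cover the compact set by finitely many sets so small that any two forms in one of them have $|\operatorname{Res}|<q^{-4}$. By (2.1), each contains $Qg$ for at most two $Q\in\mathcal X$, whatever $g$ is. This proves the first assertion.

The mean value therefore defines a $G$-invariant Radon measure on $\mathcal V$. On each orbit, such a measure is a constant multiple of $dQ$. By (1.4), the orbit of a form with $m\in K_\infty^\times$ is determined by the class of $m$ modulo squares. The remaining forms have measure zero. $\blacksquare$

Now fix $\mathfrak d_1,\mathfrak d_2$, and let $\mathfrak d$ be their least common multiple. Write $\sigma=\sigma(\mathfrak d_1,\mathfrak d_2)$, and define $\Theta'$ as above with $\mathcal X(\mathfrak d_1,\mathfrak d_2)$ in place of $\mathcal X$. This set is invariant under the congruence subgroup
$$\Gamma'=\{\gamma\in\Gamma:\ \det(\gamma\xi_j,\xi_j)\equiv0\bmod\mathfrak d_j\ \text{ for }j=1,2\}.$$
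We write $\|\cdot\|_2$ for the norm of $L^2(\Gamma'\backslash G)$.

**Lemma 2.2.** *The mean value of $\Theta'\Phi$ on $\Gamma'\backslash G$ is $\sigma\int\Phi(Q)\kappa(m)\,dQ$. If $\Phi\ge0$, then*
$$\|\Theta'\Phi\|_2^2\le\rho(\mathfrak d)\int_{\Gamma\backslash G}\ \sum_{\substack{Q,Q'\in\mathcal X\\ \operatorname{Res}(Q,Q')\equiv0\bmod\mathfrak d}}\Phi(Qg)\Phi(Q'g)\,dg .\tag{2.2}$$

**Proof.** At each $\mathfrak p\mid\mathfrak d$, the congruences prescribe as zeros of $Q$ either one point of $\mathbb P^1(\mathfrak O/\mathfrak p)$, or an ordered pair of distinct points. Call this collection of data the configuration $\Xi$. Its stabiliser in $\Gamma$ is $\Gamma'$.

The group $\Gamma$ maps onto $\prod_{\mathfrak p\mid\mathfrak d}SL(2,\mathfrak O/\mathfrak p)$, and each factor is doubly transitive on its projective line. So, as $\gamma$ runs over $\Gamma'\backslash\Gamma$, the configuration $\gamma^{-1}\Xi$ runs once over all configurations of the same shape. Counting these shows that $\sigma=\rho(\mathfrak d)/[\Gamma:\Gamma']$.

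The value $\Theta'\Phi(\gamma g)$ is the sum of $\Phi(Qg)$ over those $Q\in\mathcal X$ that vanish on $\gamma^{-1}\Xi$. Each $Q\in\mathcal X$ has exactly $\rho(\mathfrak p)\in\{0,2\}$ projective zeros modulo $\mathfrak p$, and so vanishes on exactly $\rho(\mathfrak d)$ configurations. If $Q$ and $Q'$ vanish on a common configuration, their resultant vanishes modulo $\mathfrak d$. Both assertions follow on summing over $\gamma$ and integrating over $\Gamma\backslash G$. $\blacksquare$

We next construct the test functions. Let $\delta>0$ be small. Let $T_0,T_1,T_2\ge1$ be real, and suppose that the numbers $Z_j=T_j^{2d}$ satisfy $Z_0Z_1Z_2=X$. Let $e\in K_\infty^\times$ have all its components equal to $\pm1$.

Choose a continuous probability density $\Phi_0\ll\delta^{-C}$ on $(\mathcal V,dQ)$, supported where $(m,s)=(e,0)+O(\delta)$. Choose a smooth probability density $\phi$ on $G$, supported within $O(\delta)$ of the identity, whose derivatives of order at most $\ell$ are $O(\delta^{-C})$. Put
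$$\Phi_1=\Phi_0*a[T_1]*\phi,\qquad k=\phi*a[T_2]*\phi,\qquad\Phi_2=\Phi_1*\bigl(\phi*a[T_0]*\phi\bigr)*k .\tag{2.3}$$
All three are probability densities.

**Lemma 2.3.** (i) *On the support of $\Phi_1$ one has $(m,s)=T_1^2\bigl((e,0)+O(\delta)\bigr)$. On that of $\Phi_2$ one has $(m,s)=X^{1/d}\bigl((e,0)+O(\delta)\bigr)$.*

(ii) *$\sup\Phi_1\ll\delta^{-C}Z_1^{-1}$.*

(iii) *The function $J(g)=\int_Gk(h)k(hg)\,dh$ vanishes unless $\|g_v\|\ll T_2^2$ for all $v$, and $J(g)\ll\delta^{-C}Z_2^{-1}H(g)^{-1}$.*

**Proof.** (i) Suppose that $Q\in\mathcal V$ has $(m,s)=T^2((e,0)+O(\delta))$ with $T\ge1$. Then $l=(s^2-\Delta)/(4m)=O(T^2)$. Hence $Qh$ satisfies the same condition, with a larger implicit constant, whenever $h=1+O(\delta)$. For $T'\ge1$, the form $Qa[T']$ satisfies it with $TT'$ in place of $T$. Apply these two observations to the factors in (2.3), and note that $(T_0T_1T_2)^2=X^{1/d}$.

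(ii) By (1.4), $\Phi_1(Q)$ is at most $O(\delta^{-C})$ times the measure of the set of $h$, in a fixed compact subset of $G$, for which $Qh=[m,s,l]$ has $|s|\ll1$ and $|m_v|\asymp T_1^2$ for all $v$. Along a coset $\{hn[x]:x\in K_\infty\}$, the coefficient $m$ is constant and $s$ changes by $2mx$. The admissible $x$ therefore have measure $O(Z_1^{-1})$. Integrating over the cosets gives (ii).

(iii) In a fixed compact subset of $SL(2,K_v)$, the matrices whose lower left entry is $O(B)$ have measure $O(B^{d_v})$. We use this twice.

Write $a=a[T_2]$. Then $J$ is the density of $h_1(a^{-1}ha)h_2$, where $h_1,h,h_2$ are independent and have densities $O(\delta^{-C})$ supported in a fixed compact set $U$. Thus $J(g)$ is at most $O(\delta^{-C})$ times the measure of the pairs $(h,h_1)\in U^2$ with $g\in h_1a^{-1}haU$.

For such a pair, $\|(a^{-1}ha)_v\|\asymp\|g_v\|$. This gives the assertion about the support. It also makes the lower left entry of $h_v$ be $O(\|g_v\|T_2^{-2})$, so $h$ is confined to a set of measure $O(H(g)/Z_2)$.

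Fix $h$. If $h_1$ and $h_1'$ are both admissible, then $g^{-1}h_1'h_1^{-1}g$ is bounded. Write $g_v=o_v\,a[\|g_v\|]\,o_v'$ with $o_v,o'_v$ unitary. The lower left entry of $o_v^{-1}(h_1'h_1^{-1})_v\,o_v$ is then $O(\|g_v\|^{-2})$. So $h_1$ is confined to a set of measure $O(H(g)^{-2})$. Multiplying the two bounds proves (iii). $\blacksquare$

**Lemma 2.4.** *For every $g\in G$,*
$$\Theta'\Phi_2(g)-\sigma\kappa(e)\ll\delta^{-C}T_0^{-\theta}\,\|\Theta'\Phi_1\|_2\Bigl(\sum_{\gamma\in\Gamma'}J(g^{-1}\gamma g)\Bigr)^{1/2}.$$

**Proof.** Let $\mathcal Tu=u*\phi*a[T_0]*\phi$. Convolution with $\phi$, and its adjoint, map the unit ball of $L^2$ to vectors with $S_\ell\ll\delta^{-C}$. By Theorem 1, the operator $\mathcal T$ therefore has norm $O(\delta^{-C}T_0^{-\theta})$ on functions of mean zero. It fixes the constants.

Put $k_g(h)=\sum_{\gamma\in\Gamma'}k(h^{-1}\gamma g)$. Unfolding gives
$$\Theta'\Phi_2(g)=\langle\mathcal T\Theta'\Phi_1,k_g\rangle,\qquad\langle1,k_g\rangle=1,\qquad\|k_g\|_2^2=\sum_{\gamma\in\Gamma'}J(g^{-1}\gamma g).$$
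The mean value of $\Theta'\Phi_1$ is $\sigma\kappa(e)$, by Lemmas 2.2 and 2.3(i). Subtract this constant and apply the Cauchy–Schwarz inequality. $\blacksquare$

## §3. Summing over the Levels: the Proof of Theorem 3

In this section $\sum_{\mathfrak d_1,\mathfrak d_2}$ runs over the $O(D)$ pairs in Theorem 3. We put $S=M/X+X/M$ and $y=(X/M)^{1/(2d)}$. By (1.7), $S\le X$.

**Lemma 3.1.** $\displaystyle\sum_{\mathfrak d_1,\mathfrak d_2}\|\Theta'\Phi_1\|_2^2\ll\delta^{-C}X^{o(1)}\,(1+D/Z_1).$

**Proof.** Apply (2.2). For each pair $\mathfrak d_1,\mathfrak d_2$, the terms with $Q'=\pm Q$ contribute at most
$$2\rho(\mathfrak d)\,\sup\Phi_1\int_{\Gamma\backslash G}\Theta\Phi_1\,dg\ll\delta^{-C}X^{o(1)}Z_1^{-1},$$
by Lemmas 2.1 and 2.3(ii).

In any other non-zero term, $q^4\operatorname{Res}(Q,Q')$ is a non-zero integer of $K$. It has size $X^{O(1)}$, by $G$-invariance and Lemma 2.3(i). Such a term therefore occurs for at most $X^{o(1)}$ pairs $\mathfrak d_1,\mathfrak d_2$. In total these terms contribute $\ll X^{o(1)}\sup(\Theta\Phi_1)^2$. Since $\Theta\Phi_1$ is an average of translates of $\Theta\Phi_0$, it is $O(\delta^{-C})$ by Lemma 2.1. $\blacksquare$

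**Lemma 3.2.** *Let $g=a[y]h$, with $h$ in a fixed compact set. Then*
$$\sum_{\mathfrak d_1,\mathfrak d_2}\ \sum_{\gamma\in\Gamma'}J(g^{-1}\gamma g)\ll\delta^{-C}X^{o(1)}\Bigl(1+\frac{DE+S}{Z_2}\Bigr).$$

**Proof.** Conjugation by $h$ changes norms only by bounded factors, so we may consider
$$\gamma^y=a[y]^{-1}\gamma\,a[y]=\begin{pmatrix}\gamma_{11}&y^{-2}\gamma_{12}\\ y^2\gamma_{21}&\gamma_{22}\end{pmatrix}.$$
Split the relevant $\gamma\in\Gamma$ into $X^{o(1)}$ classes, in each of which $\|\gamma^y_v\|\asymp B_v$ with $1\le B_v\ll T_2^2$. Put $B=\prod_vB_v^{d_v}$, so that $B\ll Z_2$. In such a class $J\ll\delta^{-C}(Z_2B)^{-1}$. It therefore suffices to show that the class gives
$$\ll X^{o(1)}B\,(B+S+DE)\tag{3.1}$$
triples $(\gamma,\mathfrak d_1,\mathfrak d_2)$ with $\gamma\in\Gamma'$.

By (1.1) there are $O(B^2)$ choices of $\gamma_{11},\gamma_{22}$. If $\gamma_{11}\gamma_{22}\ne1$, the divisor bound leaves $X^{o(1)}$ choices for the other entries. If $\gamma_{11}\gamma_{22}=1$, then there are $X^{o(1)}$ choices for the diagonal, one of the other entries is zero, and the last has $O(SB)$ choices. So the class contains $\ll X^{o(1)}B(B+S)$ matrices. If both numbers $\det(\gamma\xi_j,\xi_j)$ are non-zero, then $\gamma\in\Gamma'$ for at most $X^{o(1)}$ pairs $\mathfrak d_1,\mathfrak d_2$. These triples satisfy (3.1).

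Otherwise $\gamma\xi_j=u\xi_j$ for some $j$ and some unit $u$, and we allow all $O(D)$ pairs. As $u$ is an eigenvalue of $\gamma^y$, there are $X^{o(1)}$ choices for it.

In Case I, $\gamma$ is then determined by $\gamma_{12}$, which has $O(1+BX/M)$ possible values. In Case II,
$$\gamma=n[t_j]\begin{pmatrix}u^{-1}&0\\ \gamma_{21}&u\end{pmatrix}n[-t_j],$$
and $\gamma_{21}$ has $O(1+BM/X)$ possible values. Either way the number of values is $O(BE)$, and (3.1) follows. $\blacksquare$

*The Proof of Theorem 3.*

We may suppose that $X$ is large. After splitting $W$ into finitely many pieces, we may also suppose that its first argument lies in one coset $e(K_\infty^\times)^2$. Take
$$Z_1=D,\qquad Z_2=DE+S,\qquad Z_0=X/(Z_1Z_2).$$
Then $Z_0\ge X^\varepsilon$ by (1.7). Lemmas 2.4, 3.1 and 3.2, with the Cauchy–Schwarz inequality, give
$$\sum_{\mathfrak d_1,\mathfrak d_2}\bigl|\Theta'\Phi_2(a[y]h)-\sigma\kappa(e)\bigr|\ll\delta^{-C}X^{-\varepsilon\theta/(2d)+o(1)},\tag{3.2}$$
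uniformly for $h$ in a fixed compact set.

We now approximate $F$ by a superposition of translates of $\Phi_2$. For $p=(m,s)$ in the support of $W$, put $h_p=a[\sqrt{em}\,]\,n[s/(2m)]$. These elements lie in a fixed compact set, and the choice of square root does not affect their action on forms. By (1.4), $h_p$ sends a form whose first two coefficients are $(m_1,s_1)$ to one whose first two coefficients are $(em_1m,\ s_1+em_1s)$. Define
$$\widetilde F(Q)=X\int W(p)\,\Phi_2\bigl(Q\,a[y]\,h_p^{-1}\bigr)\,\frac{dm\,ds}{Nm}.$$

Let $Qa[y]$ have first two coefficients $X^{1/d}p_0$, with $p_0=(m_0,s_0)$. Then $F(Q)=W(p_0)$. The form $Qa[y]h_p^{-1}$ has first two coefficients $X^{1/d}(m_1,s_1)$, where
$$m=em_0/m_1,\qquad s=e(s_0-s_1)/m_1 .$$
This change of variables turns $dm\,ds/Nm$ into $dm_1\,ds_1/(Nm_1)^2$. Hence $\widetilde F(Q)$ is the average of $W(p)/Nm_1$ with respect to the probability measure $\Phi_2\,dQ$.

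By Lemma 2.3(i), we have $(m_1,s_1)=(e,0)+O(\delta)$ in this average. Therefore $\widetilde F=F+O(\delta)$, and both functions vanish unless $p_0$ lies in a fixed compact set.

There are $\ll X^{1+o(1)}$ forms of $\mathcal X$ in that region: the middle coefficient has $O(X)$ values, and the divisor bound applies to the other two. Since $Q(\xi_j)\ne0$, each of them lies in at most $X^{o(1)}$ of the sets $\mathcal X(\mathfrak d_1,\mathfrak d_2)$. Replacing $F$ by $\widetilde F$ in the sums of Theorem 3 therefore costs $O(\delta X^{1+o(1)})$ in all.

Finally,
$$\sum_{Q\in\mathcal X(\mathfrak d_1,\mathfrak d_2)}\widetilde F(Q)=X\int W(p)\,\Theta'\Phi_2\bigl(a[y]h_p^{-1}\bigr)\,\frac{dm\,ds}{Nm},$$
while $X\int W(p)\,dm\,ds/Nm=\int F\,dQ$. By (3.2), the total error in Theorem 3 is
$$\ll X^{1+o(1)}\bigl(\delta+\delta^{-C}X^{-\varepsilon\theta/(2d)}\bigr).$$
The choice $\delta^{C+1}=X^{-\varepsilon\theta/(2d)}$ completes the proof. $\blacksquare$

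## §4. The Proofs of Theorems 4 and 5

Fix representatives $\mathfrak a\mid q$ of the ideal classes. Each ideal $\mathfrak m$ equals $m\mathfrak a^{-1}$ for one such $\mathfrak a$ and some $m\in\mathfrak a$, unique up to a unit. Let $\mathcal X_{\mathfrak a}$ be the set of $[m,s,l]\in\mathcal V$ with
$$m\in\mathfrak a,\qquad m\mathfrak a^{-1}+q\mathfrak O=\mathfrak O,\qquad s\in2az_0+b+2aq\mathfrak O,\qquad l\in a\,\mathfrak a^{-1}.\tag{4.1}$$

**Lemma 4.1.** *The set $\mathcal X_{\mathfrak a}$ is a $\Gamma$-invariant subset of $q^{-1}\mathfrak O^3$. Through $s=2az+b$, it corresponds bijectively to the pairs $(m,z)$ for which $\mathfrak m=m\mathfrak a^{-1}$ is an ideal coprime to $q$, $z\equiv z_0\bmod q$, and $\mathfrak m\mid f(z)$. For $\mathfrak n$ coprime to $q$, one then has $\mathfrak m\mathfrak n\mid f(z)$ if and only if $l\equiv0\bmod\mathfrak n$.*

**Proof.** The inclusion holds because $\mathfrak a\mid q$. An element of $\Gamma$ changes a form in $q^{-1}\mathfrak O^3$ by an element of $q^2\mathfrak O^3$, and this preserves (4.1). The other assertions follow from $l=af(z)/m$. $\blacksquare$

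We avoid having to evaluate $\kappa$ by using a weight of integral zero. Put
$$X_j=X^j,\qquad\psi_j(z)=\frac X{X_j}\,\psi\bigl(z/X_j^{1/d}\bigr)\quad(j=1,2),\qquad\psi^*=\psi_1-\psi_2 .$$
By (1.2), applied with $X^2$ in place of $X$,
$$r(\mathfrak m)=\sum_{\substack{z\equiv z_0\bmod q\\ \mathfrak m\mid f(z)}}\psi^*(z)+O(X^{-10})\qquad(N\mathfrak m\ll X^{3/2}).\tag{4.2}$$
In sums over forms, $z$ now stands for $(s-b)/(2a)$.

*The Proof of Theorem 4.*

By (1.3), we may assume $P\ge X^{1-\varepsilon}$. Dirichlet's unit theorem provides a smooth $\chi$ on $K_\infty^\times$, invariant under positive real scalars and compactly supported modulo them, with $\sum_{u\in\mathfrak O^\times}\chi(ux)=1$. By (4.2) and Lemma 4.1, the inner sum in the theorem is, up to a negligible error, the sum over our representatives $\mathfrak a$ of
$$\sum_{\substack{Q\in\mathcal X_{\mathfrak a}\\ m\equiv0\bmod\mathfrak d}}\chi(m)\,V\Bigl(\frac{Nm}{P\,N\mathfrak a}\Bigr)\bigl(\psi_1(z)-\psi_2(z)\bigr).$$

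To the part involving $\psi_j$ we apply Case I of Theorem 3, with $X_j$ in place of $X$, and with $M=P$, $D_1=X^{1/2-\varepsilon}$, $D_2=1$. The left-hand side of (1.7) is $O(X^{1-\varepsilon})$ for $j=1$, and $O(X^{2-\varepsilon})$ for $j=2$. So (1.7) holds with a smaller $\varepsilon$.

The errors are $O((X/X_j)X_j^{1-\eta})=O(X^{1-\eta})$. The main terms cancel on integration with respect to $s$, since $\int\psi^*=0$. $\blacksquare$

*The Proof of Theorem 5.*

By (1.3), the terms with $N\mathfrak m\le X^{3/4}$ are negligible. It suffices to bound the part $\mathcal B$ of the sum in which $\mathfrak m$ lies in one ideal class and $M<N\mathfrak m\le2M$, where $X^{3/4}\le M\le X^{1-\varepsilon}$.

Write each such ideal as $m\mathfrak a^{-1}$, with $m/M^{1/d}$ in a fixed compact subset of $K_\infty^\times$. Let $V\in C_c^\infty(K_\infty^\times)$ be non-negative, and at least $1$ on that subset. Put $L(l)=\sum_{\mathfrak n}\beta_{\mathfrak n}\mathbf 1_{l\equiv0\bmod\mathfrak n}$, the sum being over $N\mathfrak n\le X^{1/4-\varepsilon}$.

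By (4.2) and Lemma 4.1, the inner sum in the theorem is, up to a negligible error, the sum of $\psi^*(z)L(l)$ over the forms of $\mathcal X_{\mathfrak a}$ with first coefficient $m$. The matrices $n[t]$ with $t\in q^3\mathfrak O$ act freely on these forms, sending $z$ to $z+mt/a$. There are $O(\rho(\mathfrak m))$ orbits. The Cauchy–Schwarz inequality gives $\mathcal B^2\ll1+X^{o(1)}M\mathcal S$, where
$$\mathcal S=\sum_{\text{orbits }\mathcal O\subset\mathcal X_{\mathfrak a}}V\bigl(m/M^{1/d}\bigr)\Bigl|\sum_{Q\in\mathcal O}\psi^*(z)L(l)\Bigr|^2 .$$
Expanding the square, we obtain
$$\mathcal S=\sum_{t\in q^3\mathfrak O}\ \sum_{\mathfrak n_1,\mathfrak n_2}\beta_{\mathfrak n_1}\overline{\beta_{\mathfrak n_2}}\sum_{Q\in\mathcal X_{\mathfrak a}(\mathfrak n_1,\mathfrak n_2)}V\bigl(m/M^{1/d}\bigr)\,\psi^*(z)\,\psi^*(z+mt/a),\tag{4.3}$$
where the congruence conditions are taken with $\xi_1=(0,1)$ and $\xi_2=(t,1)$.

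Let $\mathcal S_{ij}$ be the sum obtained on replacing the two factors $\psi^*$ by $\psi_i$ and $\psi_j$. Since $\mathcal S_{21}=\overline{\mathcal S_{12}}$, we need only consider $i\le j$. Only the $O(X_j/M)$ values of $t$ with $|t|\ll(X_j/M)^{1/d}$ contribute. For each of them the weight is $X^2/(X_iX_j)$ times a function of $(m/M^{1/d},s/X_i^{1/d})$ with supremum and Lipschitz constant $O(1)$.

Apply Case II of Theorem 3, with $X_i$ in place of $X$ and $D_1=D_2=X^{1/4-\varepsilon}$. Here $E\le2$, and the left-hand side of (1.7) is $O(X^{1-4\varepsilon}+X_iX^{-1/4})$, as required. The resulting error is
$$\ll\frac{X_j}M\cdot\frac{X^2}{X_iX_j}\cdot X_i^{1-\eta}\ll\frac{X^{2-\eta}}M .$$

The conjugate of the main term for $(i,j)=(1,2)$ is the corresponding expression for $(2,1)$. To see this, exchange $\mathfrak n_1$ and $\mathfrak n_2$, replace $t$ by $-t$, and translate $z$. The main terms therefore combine to give
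$$\mathcal M=\sum_{\mathfrak n_1,\mathfrak n_2}\beta_{\mathfrak n_1}\overline{\beta_{\mathfrak n_2}}\int V\bigl(m/M^{1/d}\bigr)\,\psi^*(z)\sum_{t\in q^3\mathfrak O}\sigma(\mathfrak n_1,\mathfrak n_2)\,\psi^*(z+mt/a)\ \kappa(m)\,dQ .$$
By (1.6),
$$\sigma(\mathfrak n_1,\mathfrak n_2)=\sum_{\mathfrak e\mid(\mathfrak n_1,\mathfrak n_2)}\sigma_{\mathfrak e}\,\mathbf 1_{t\in\mathfrak e},\qquad\sigma_{\mathfrak e}\ll\frac{X^{o(1)}N\mathfrak e}{N\mathfrak n_1\,N\mathfrak n_2},$$
with $\sigma_{\mathfrak e}$ independent of $t$. By (1.2), and because $\int\psi^*=0$, we have $\sum_{t\in q^3\mathfrak e}\psi^*(z+mt/a)\ll1$ for every $\mathfrak e$. Since $\int|\psi^*|\ll X$, it follows that
$$\mathcal M\ll X^{1+o(1)}\sum_{\mathfrak n_1,\mathfrak n_2}\ \sum_{\mathfrak e\mid(\mathfrak n_1,\mathfrak n_2)}\frac{N\mathfrak e}{N\mathfrak n_1\,N\mathfrak n_2}\ll X^{1+o(1)}.$$
Hence $\mathcal B^2\ll X^{o(1)}(MX+X^{2-\eta})$. As $M\le X^{1-\varepsilon}$, the theorem follows. $\blacksquare$

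## §5. The Proofs of Theorems 6 and 7

Throughout this section $X=R^d$. We first put Theorem 5 in the form needed for Theorem 2.

**Lemma 5.1.** *Let $|\alpha_{\mathfrak b}|,|\alpha'_{\mathfrak k}|,|\beta_{\mathfrak n}|\le1$. Then*
$$\sum_{\substack{N(\mathfrak b\mathfrak k)\le X^{1-\varepsilon},\ N\mathfrak n\le X^{1/4-\varepsilon}\\ \mathfrak b\mathfrak n\ \text{squarefree}}}\alpha_{\mathfrak b}\,\alpha'_{\mathfrak k}\,\beta_{\mathfrak n}\,r(\mathfrak b\mathfrak k\mathfrak n)\ll X^{1-\eta}.$$

**Proof.** Restrict $\alpha$ and $\beta$ to squarefree ideals, and detect $(\mathfrak b,\mathfrak n)=1$ by a Möbius sum over common divisors $\mathfrak e$. Let $\eta_1$ be the saving in Theorem 5. By that theorem and the divisor bound, the terms with $N\mathfrak e\le X^{\eta_1/2}$ contribute $\ll X^{1-\eta_1/2+o(1)}$.

Each larger $\mathfrak e$ has $N\mathfrak e\le X^{1/4}$, and $\mathfrak e^2$ divides the modulus. By (1.3), it contributes
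$$\ll X^{o(1)}\bigl(A(\mathfrak e^2)+X/N\mathfrak e^2\bigr)\ll X^{1+o(1)}/N\mathfrak e^2 .$$
These terms also sum to $\ll X^{1-\eta_1/2+o(1)}$. $\blacksquare$

*The Proof of Theorem 6.*

By the Chinese remainder theorem, choose $z_0$ with $f(z_0)$ coprime to $q$. Put $w=X^{3/10}$ and $u_{\mathfrak p}=\log N\mathfrak p/\log w$. Following Richert [18], consider
$$\mathcal W=\sum_{\substack{z\equiv z_0\bmod q\\ (f(z),\mathfrak P(w))=1}}\psi(z/R)\Bigl(1-\frac43\sum_{\substack{\mathfrak p\mid f(z)\\ w\le N\mathfrak p<w^3}}\Bigl(1-\frac{u_{\mathfrak p}}3\Bigr)\Bigr).$$

We apply Theorem 2 with $g(\mathfrak p)=\rho(\mathfrak p)/N\mathfrak p$. For the term $1$, use lower bound weights of level $w^4=X^{6/5}$. For the primes with $P/2\le N\mathfrak p<P$, where $P=w^3/2^j$, use upper bound weights of level $w^4/P$.

In every case take $D_2=X^{11/50}$. The other factor of the modulus, including $\mathfrak p$ when present, has norm at most $X^{49/50}$. So Lemma 5.1 bounds the sum of all the remainders by $O(X^{1-\eta})$. By (1.5) and partial summation,
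$$\mathcal W\ge2e^{\gamma_0}\,\Pi(w)\,Y\Bigl(\frac{\log3}4-\frac43\int_1^3\frac{1-u/3}{u(4-u)}\,du-O(\varepsilon)\Bigr).$$
The integrand equals $1/(4u)-1/(12(4-u))$, so the integral is $(\log3)/6$. The bracket is therefore $(\log3)/36-O(\varepsilon)$, and $\mathcal W\gg X/\log X$. Hence $\gg X/\log X$ integers $z$ have a positive weight.

By (1.3), only $O(X^{9/10})$ of these have $\mathfrak p^2\mid f(z)$ for a prime with $w\le N\mathfrak p<w^3$. For any other, let $\Omega$ be the number of prime ideal factors of $f(z)$, counted with multiplicity. Primes with $N\mathfrak p\ge w^3$ have $1-u_{\mathfrak p}/3\le0$, so positivity of the weight gives
$$\Omega-\frac{\log Nf(z)}{3\log w}<\frac34 .$$
Since $Nf(z)\ll X^2$, we find that $\Omega<\frac34+\frac{20}9+o(1)<3$.

It remains to consider the norm. If $\Omega=2$, both prime factors have norm between $X^{3/10}$ and $O(X^{17/10})$. By (1.3), the primes in that range with residue degree at least $2$ divide $f(z)$ for only $O(X^{17/20})$ of our $z$. The primes with residue degree at least $3$ and $X^{3/10}\le N\mathfrak p\ll X^2$ account for $O(X^{4/5})$ more. After these $z$ are removed, $Nf(z)$ has at most two prime factors. $\blacksquare$

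*The Proof of Theorem 7.*

Take $z_0=0$, and replace $q$ by $(q\,Nc)^2$. The part of $f(z)$ composed of primes dividing $q$ is then the same for all $z\equiv0\bmod q$. As $Nf(z)\asymp X^2$ on the support of $\psi(z/R)$, summing $\log Nf(z)$ gives
$$\sum_{\mathfrak p}\sum_{j\ge1}A(\mathfrak p^j)\log N\mathfrak p=2Y\log X+O(X).$$
Terms with $j\ge2$ have $N\mathfrak p^j\ll X^2$, and contribute $O(X)$ by (1.3). Primes of norm at most $X$ contribute $Y\log X+O(X)$, by (1.3) and (1.5). Thus
$$\sum_{N\mathfrak p>X}A(\mathfrak p)\log N\mathfrak p=Y\log X+O(X).\tag{5.1}$$

Choose a smooth $V\ge0$, supported in $[1/2,2]$, with $\sum_{j\in\mathbb Z}V(t/2^j)=1$ for $t>0$. Then $\int V(t)\,dt/t=\log2$. Let $P=X^\nu$ be a power of $2$ with $X/2\le P\le2X^{1.26}$, and put
$$D=X^{\max\{7/4-\nu,\,1/2\}-4\varepsilon},\qquad w=D^{1/2}.$$
With the upper bound weights of Theorem 2,
$$\sum_{\mathfrak p}V(N\mathfrak p/P)A(\mathfrak p)\le\sum_{\mathfrak d}\lambda^+_{\mathfrak d}\sum_{\mathfrak m:\ \mathfrak d\mid\mathfrak m}V(N\mathfrak m/P)\Bigl(\frac{\rho(\mathfrak m)}{N\mathfrak m}Y+r(\mathfrak m)\Bigr).\tag{5.2}$$

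We claim that the remainders contribute $O(X^{1-\eta})$. For $\nu\ge5/4$, this follows from Theorem 4. For $\nu<5/4$, factor the weights with $D_1=X^{3/2-\nu-3\varepsilon}$ and $D_2=X^{1/4-\varepsilon}$. Write $\mathfrak d=\mathfrak b\mathfrak n$ accordingly, and $\mathfrak m=\mathfrak b\mathfrak k\mathfrak n$.

If $N\mathfrak n\le X^{\nu-1+2\varepsilon}$, then $N\mathfrak d\le X^{1/2-\varepsilon}$, and Theorem 4 applies. Otherwise $N(\mathfrak b\mathfrak k)\le X^{1-\varepsilon}$, and Lemma 5.1 applies once the variables in $V$ are separated by Mellin inversion. This proves the claim.

For the main term, note that $Z(s)=\sum_{\mathfrak m}\rho(\mathfrak m)N\mathfrak m^{-s}$ is $\zeta_{K(\sqrt\Delta)}(s)/\zeta_K(2s)$ with the Euler factors above $q$ removed. Let $c_0$ be its residue at $s=1$. Restricting to multiples of a squarefree $\mathfrak d$ multiplies $Z(s)$ by $\prod_{\mathfrak p\mid\mathfrak d}\rho(\mathfrak p)/(N\mathfrak p^s+1)$. Moving the contour to $\operatorname{Re}s=3/4$, we get
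$$\sum_{\mathfrak m:\ \mathfrak d\mid\mathfrak m}V(N\mathfrak m/P)\frac{\rho(\mathfrak m)}{N\mathfrak m}=c_0\,g(\mathfrak d)\log2+O\Bigl(\frac{X^{o(1)}}{N\mathfrak d}\Bigl(\frac{N\mathfrak d}P\Bigr)^{1/4}\Bigr),$$
where now $g(\mathfrak p)=\rho(\mathfrak p)/(N\mathfrak p+1)$. These errors are negligible, since $D\le X^{3/4}$.

The factor $1-g(\mathfrak p)$ is the reciprocal of the Euler factor of $Z$ at $s=1$. Mertens' theorem therefore gives $\Pi(w)\sim e^{-\gamma_0}/(c_0\log w)$. By Theorem 2 with $\tau=2$, the right-hand side of (5.2) is at most
$$(2+O(\varepsilon))\,Y\,\frac{\log2}{\log D}.$$
We multiply by $\log(2P)$ and sum over $P$. This gives
$$\sum_{X<N\mathfrak p\le X^{1.26}}A(\mathfrak p)\log N\mathfrak p\le\Bigl(\int_1^{5/4}\frac{2\nu\,d\nu}{7/4-\nu}+\int_{5/4}^{1.26}4\nu\,d\nu+O(\varepsilon)\Bigr)Y\log X .$$
The first integral is $\frac72\log\frac32-\frac12<0.9192$, and the second is $0.0502$. Their sum is less than $0.97$.

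Taking $\varepsilon$ small and comparing with (5.1), we obtain
$$\sum_{N\mathfrak p>X^{1.26}}A(\mathfrak p)\log N\mathfrak p\gg X\log X .$$
Each $z$ contributes $O(\log X)$ to this sum. So $\gg X$ integers $z$ contribute, which is the assertion of the theorem. $\blacksquare$
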